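\documentclass{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{subsection}
\newcommand{\num}{\par\medskip\noindent\refstepcounter{subsection}{\large\bf\thesubsection}\ \ }
\newcommand{\head}[1]{\par\medskip\noindent{\bf #1:}\ }
\newcommand{\Proof}{\par\medskip\noindent\underline{Proof:}\ \ }
\newcommand{\QED}{\hfill$\Box$\par\medskip}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cS}{\mathcal S}
\newcommand{\mat}[4]{\begin{pmatrix}#1&#2\\#3&#4\end{pmatrix}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\sn}{sn}
\DeclareMathOperator{\dn}{dn}
\DeclareMathOperator{\adj}{adj}

\begin{document}
\begin{center}{\LARGE On the uniqueness of steady capillary waves}\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\section{Introduction}

Steady plane irrotational flow with surface tension and without gravity is one of
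the few free boundary problems with explicit solutions of large amplitude.
Crapper~\cite{Cra} found a family of periodic waves on deep water in 1957.
Kinnersley~\cite{Ki} found their counterparts over a flat bed and on fluid sheets
in terms of elliptic functions. Wegmann and Crowdy~\cite{WC} found non-circular
bubbles surrounded by a circulating flow.

The question is whether there are other solutions. On deep water, Okamoto and
Sh\=oji~\cite{OS} excluded bifurcation from Crapper's waves, and
Okamoto~\cite{Ok} proved uniqueness under an additional positivity assumption.
Solitary waves were excluded by Ifrim and Tataru~\cite{IT}, and in finite depth
by Ifrim, Pineau, Tataru and Taylor~\cite{IPTT}. Niebel~\cite{Ni} proved that
bubbles of small Weber number are circular. To our knowledge, the general
uniqueness problem has remained open even for periodic waves on deep water. For
sheets, the computations of Blyth and Vanden-Broeck~\cite{BV} indicate that
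Kinnersley's list is incomplete.

We will show that the waves of Crapper and Kinnersley are the only ones on deep
water and over a flat bed, respectively, and that the bubbles of Wegmann and
Crowdy are the only non-circular ones. The waves are not assumed to be symmetric,
to be graphs, or even to be periodic. We require only that the speed of the fluid
is bounded and bounded away from zero.

The method comes from the work of Dorfmeister and Haak~\cite{DH} on surfaces of
constant mean curvature. They study a translational symmetry through the matrix
$\chi(\lambda)$ by which it acts on the extended frame. The eigenlines of $\chi$
are under control on one side of the unit circle. A reality condition carries
this control to the other side, the data become rational in $\lambda$, and the
surface is of finite type. We use the same mechanism, with reflections in the
boundary of the fluid in place of the translation. In~\cite{DH} the rational
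functions can have arbitrarily high degree. The new point here is a positivity
property (Lemma~\ref{pos}) which bounds the degree.

\num\label{def}
Let $w=x+iy$ be the complex potential of the flow, up to a real factor, and let
$z(w)$ be the position. We write
\[
\frac{dz}{dw}=e^{\omega},\qquad \omega=\tau+i\theta,\qquad v=\tfrac12\omega'.
\]
The speed is proportional to $e^{-\tau}$, and a streamline has curvature
$e^{-\tau}\theta_x$. On a free boundary with the fluid on the side of smaller
$y$, the laws of Bernoulli and Laplace therefore give
\begin{equation}\label{bc}
\theta_x=\alpha e^{-\tau}-\beta e^{\tau}.
\end{equation}
Here $\alpha>0$ is inversely proportional to the surface tension, and
$\beta\in\R$ is proportional to the Bernoulli constant.

\head{Definition} We consider functions $\omega\in C^1(\Omega)$, holomorphic in
the interior of $\Omega$, which solve one of the following problems.
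\begin{description}
\item[(D)] \emph{Deep water.} $\Omega=\{y\le0\}$, \eqref{bc} holds for $y=0$, and
$\tau$ is bounded.
\item[(F)] \emph{Flat bed.} $\Omega=\{0\le y\le h\}$, \eqref{bc} holds for $y=h$,
$\theta=0$ for $y=0$, and $\tau$ is bounded.
\item[(V)] \emph{Bubble in a vortex.} $\Omega=\{y\le0\}$, \eqref{bc} holds for
$y=0$, and $z=Z(e^{iw})$. Here $Z$ maps $\{|\zeta|>1\}$ conformally onto the
exterior of a smooth Jordan curve, and $Z(\infty)=\infty$.
\item[(S)] \emph{Periodic sheet.} $\Omega=\{0\le y\le h\}$, \eqref{bc} holds for
$y=h$, it holds with $-\theta_x$ in place of $\theta_x$ for $y=0$, and
$\omega(w+L)=\omega(w)$ for some $L>0$.
\end{description}

\head{Remark} Smooth periodic waves and smooth solitary waves have bounded $\tau$.
In (D), (F) and (S) we do not require $z$ to be injective. Some bound on $\tau$ is
needed in (D), since the solutions of (V) satisfy all the other conditions.

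\num\label{main}
Our result is the following

\head{Theorem} {\em
1. The nonconstant solutions of {\rm(D)} are precisely Crapper's waves
\[
\frac{dz}{dw}=C\Big(\frac{1+X}{1-X}\Big)^2,\qquad X=X_0e^{-inw},
\]
where $n>0$, $0<|X_0|<1$ and
$\displaystyle\frac{\alpha}{|C|}=\beta|C|=\frac n2\,\frac{1-|X_0|^2}{1+|X_0|^2}$.

2. The nonconstant solutions of {\rm(F)} are precisely Kinnersley's waves
\[
\frac{dz}{dw}=C\dn^2(\mu(w-x_0),k),
\]
where $C>0$, $x_0\in\R$, $0<k<1$, $0<\mu h<\mathbf K(k')$ and
\[
\alpha=C\mu k'^2\sn(2\mu h,k'),\qquad \beta=C^{-1}\mu\sn(2\mu h,k').
\]
Here $k'=\sqrt{1-k^2}$ and $\mathbf K$ is the complete elliptic integral of the
first kind.

3. The non-circular solutions of {\rm(V)} are precisely those maps
\[
Z(\zeta)=Z_0+C\zeta\,\frac{1-X/\epsilon}{1-\epsilon X},\qquad
X=X_0\zeta^{-n},\quad \epsilon=\frac{n-1}{n+1},
\]
with an integer $n\ge2$ and $0<|X_0|<1$, which are injective on $|\zeta|\ge1$. The
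constants $\alpha,\beta$ are given by \eqref{ab}.

4. For every solution of {\rm(S)} there are constants $C_0,C_1,C_2$ such that
\begin{equation}\label{ode4}
v'''=6v^2v'+C_0v'+C_1e^{\omega}+C_2e^{-\omega}.
\end{equation}}

In Chapter~\ref{frames} we attach to $\omega$ a linear system with a spectral
parameter, and we show that a free boundary acts on its solutions by an
antilinear reflection. Chapter~\ref{half} treats the half-plane. There the
reflection continues a distinguished solution to a rational function of the
spectral parameter with at most one pole.

In Chapter~\ref{strip} we treat the strip. The two reflections compose to a
monodromy $\chi$, and we obtain a polynomial Killing field of low degree by
counting the points where $\chi$ is scalar. Chapter~\ref{explicit} derives the
formulas above. It also shows that bubbles of Weber number at most $3$ are
circular, and that this bound is sharp.

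\section{Extended frames and reflections}\label{frames}

We put $\gamma=\frac12$ in case (V) and $\gamma=0$ otherwise. The mean value over
a period in $x$ is written $\langle\cdot\rangle$.

\num\label{reg}
We begin with some bounds and with the sign of $\beta$.

\head{Lemma} {\em
a) $\omega$ is smooth on $\Omega$, and $v,v'$ are bounded.

b) In case {\rm(D)}, $v=O((1+|y|)^{-1})$ and $v'=O((1+|y|)^{-2})$. In case
{\rm(V)}, $v-\frac i2$ and $v'$ are $O(e^y)$.

c) We have $\beta>0$, except possibly for circular solutions of {\rm(V)}.}

\Proof In case (V), $\omega-iw$ is a holomorphic function of $e^{-iw}$ in the unit
disk, smooth up to the boundary. This gives a) and b). In the other cases $\tau$
is a bounded harmonic function whose normal derivative is, by $\tau_y=-\theta_x$,
a smooth function of $\tau$. The local H\"older and Schauder estimates for the
Neumann problem give a), and the interior estimates for harmonic functions give b).

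Suppose $\beta\le0$. Then $\theta_x$ has a positive lower bound on the upper
boundary. This is impossible in (F) and (S), where $\theta$ is bounded. In (D) the
bounded harmonic function $\tau_y$ would have a negative upper bound on $\Omega$,
although $\tau$ is bounded.

In case (V) we use an isoperimetric argument (compare~\cite{Ni}). Let $2\pi\ell$
be the length of the curve and $\pi R^2$ the enclosed area. By \eqref{bc},
$(e^{i\theta})_x=i\alpha/\overline{z_x}-i\beta z_x$. We multiply by $-\bar z$ and
take mean values. The function $z/z'$ is holomorphic in $e^{-iw}$, with value $-i$
at the origin. Hence, for either sign of $\beta$,
\begin{equation}\label{poho}
\ell=\alpha-\beta R^2 .
\end{equation}
The mean of \eqref{bc} is $1=\alpha\langle e^{-\tau}\rangle-\beta\ell$. Moreover
$\ell\langle e^{-\tau}\rangle\ge1$, with equality only if $\tau$ is constant on
the boundary. For $\beta\le0$ the isoperimetric inequality $\ell\ge R$ now gives
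$\ell\ge\alpha-\beta\ell^2\ge\alpha-\beta R^2=\ell$. So $\tau$ is constant on the
boundary, and the curve is a circle. \QED

From now on we assume $\beta>0$. We set
\[
A=\alpha e^{-\tau},\qquad B=\beta e^{\tau},\qquad
\kappa=\sqrt{\alpha\beta+\gamma^2}.
\]
On a free boundary, $A$ and $B$ lie between two positive constants.

\num\label{transport}
For $\lambda\in\C$ put $\lambda_\pm=\lambda\pm\gamma$ and consider the system
\begin{equation}\label{lax}
\Psi'=U\Psi,\qquad U=\mat{v}{i\lambda_-}{i\lambda_+}{-v},\qquad
\Psi=\binom{\psi_1}{\psi_2}.
\end{equation}
A fundamental matrix of \eqref{lax} plays the role of the extended frame. The
solutions on $\Omega$ form a two-dimensional space $\cS_\lambda$, and every
solution along a horizontal line in $\Omega$ extends uniquely to an element of
$\cS_\lambda$. The determinant of two solutions is constant.

Let $\gamma=0$. Then $U=v\sigma_3+i\lambda\sigma_1$ in terms of the Pauli matrices,
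and the functions $g_1=e^{-\omega/2}\psi_1$, $g_2=e^{\omega/2}\psi_2$ satisfy
\begin{equation}\label{gauge}
g_1'=i\lambda e^{-\omega}g_2,\qquad g_2'=i\lambda e^{\omega}g_1.
\end{equation}

\head{Lemma} {\em Let $\gamma=0$. As $\lambda\to\infty$, the matrix which carries
$\Psi(w)$ to $\Psi(w+u)$ equals
\[
e^{i\lambda u\sigma_1}+O\big(|\lambda|^{-1}e^{|\Im(\lambda u)|}\big),
\]
uniformly for $w,w+u\in\Omega$ and bounded $u$.}

\Proof The substitution $\Psi=(I+\frac{v}{2i\lambda}\sigma_3\sigma_1)\tilde\Psi$
gives $\tilde\Psi'=(i\lambda\sigma_1+O(|\lambda|^{-1}))\tilde\Psi$. Now use
variation of constants and Gronwall's inequality on the segment from $w$ to
$w+u$. \QED

\num\label{refl}
For a function $M$ of $\lambda$ we write $M^*(\lambda)=\overline{M(-\bar\lambda)}$,
where matrices are conjugated entry by entry. On a free boundary we define
\begin{equation}
K(\lambda)=\mat{\lambda_+}{B}{A}{\lambda_-},\qquad \det K=\lambda^2-\kappa^2 .
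\end{equation}

\head{Proposition} {\em Let \eqref{bc} hold on a boundary line. Then there is an
antilinear map $\iota:\cS_\lambda\to\cS_{-\bar\lambda}$ such that
$\iota\Psi=\overline{K(\lambda)\Psi}$ on this line.}

\Proof We have to show $K_x+KU=U^*K$. We compute
\[
U^*K-KU=\mat{\lambda_+\big(\bar v-v+i(A-B)\big)}{(v+\bar v)B}
{-(v+\bar v)A}{\lambda_-\big(v-\bar v-i(A-B)\big)}.
\]
Since $v-\bar v=i\theta_x$, the diagonal vanishes by \eqref{bc}. Since
$v+\bar v=\tau_x$, the other entries are $B_x$ and $A_x$. \QED

\head{Remark} Thus the mirror image of $\omega$ is a B\"acklund transform of
$\omega$. Such matrices $K$, and the composition of two reflections used in
Section~\ref{count}, are familiar from the theory of integrable boundary
conditions~\cite{Sk,BT,GZ}. A Riccati equation equivalent to \eqref{bc} underlies
Crowdy's derivation of explicit solutions~\cite{Cro}.

\num\label{pos}
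For imaginary $\lambda$, the reflection $\iota$ maps $\cS_\lambda$ to itself. The
lines which it preserves satisfy the following constraint.

\head{Lemma} {\em Let $\lambda=it$ with $t\in\R$. Suppose that
$K(\lambda)\Psi=\nu\overline\Psi$ at a point of a free boundary, with $\Psi\ne0$.
Then
\begin{equation}\label{positive}
|\nu|^2=t^2+\kappa^2,\qquad
2\Re(\bar\nu\,\psi_1\psi_2)=A|\psi_1|^2+B|\psi_2|^2>0 .
\end{equation}
If $\gamma=0$, then $f=\psi_2/\psi_1$ and the principal value
$\delta=\arg\big(\nu/(\psi_1\psi_2)\big)$ satisfy
\begin{equation}\label{delta}
\frac{A}{|t|+|\nu|}\le|f|\le\frac{|t|+|\nu|}{B},\qquad
\delta=\arg\Big(B+\frac{it}{f}\Big),\qquad |\delta|\le\arctan\frac{|t|}{\kappa}.
\end{equation}}

\Proof We have $\overline KK=(t^2+\kappa^2)I$ and $\overline KK\Psi=|\nu|^2\Psi$.
This gives $|\nu|$. In components, the hypothesis reads
\begin{equation}\label{rows}
\lambda_+\psi_1+B\psi_2=\nu\bar\psi_1,\qquad
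A\psi_1+\lambda_-\psi_2=\nu\bar\psi_2 .
\end{equation}
Multiply these equations by $\bar\psi_2$ and $\bar\psi_1$, respectively, and add.
The sum $\lambda_+\psi_1\bar\psi_2+\lambda_-\psi_2\bar\psi_1$ is imaginary, because
$\lambda_-=-\overline{\lambda_+}$. This proves \eqref{positive}.

The first two statements in \eqref{delta} are read off from \eqref{rows}. Finally,
for $\gamma=0$ we have $A|\psi_1|^2+B|\psi_2|^2\ge2\kappa|\psi_1\psi_2|$. Hence
$\cos\delta\ge\kappa/|\nu|$. \QED

\section{Rationality in the half-plane}\label{half}

In this chapter $\omega$ solves (D) or (V). We write
$\Pi=\{\Re\lambda\le0\}\setminus\{0\}$.

\num\label{jost}
We first single out a solution of \eqref{lax} by its behaviour at great depth.
Solutions of this kind were used by Gasymov~\cite{Gas} for periodic potentials.

\head{Lemma} {\em There is a bounded continuous function $m=(m_1,m_2)^\top$ on
$\Omega\times\Pi$, holomorphic in $\lambda$ for $\Re\lambda<0$, such that
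$e^{i\lambda w}m\in\cS_\lambda$ and
\begin{equation}\label{mest}
m_j=1+O\Big(\frac1{|\lambda|(1+|y|)}\Big),\qquad
m_j'\to0\quad\text{as }y\to-\infty .
\end{equation}
In case {\rm(V)}, $m$ extends holomorphically to a neighbourhood of $\lambda=0$.}

\Proof Put $q_1=v^2+v'+\gamma^2$ and $q_2=v^2-v'+\gamma^2$. By Lemma~\ref{reg},
both are $O((1+|y|)^{-2})$. Consider the Volterra equations
\[
m_j(w)=1+\int_0^\infty\frac{1-e^{2\lambda s}}{2\lambda}\,(q_jm_j)(w-is)\,ds .
\]
For $\lambda\in\Pi$ the kernel is bounded by $1/|\lambda|$. Iteration gives
continuous solutions, holomorphic in each variable in the interior, with
\[
|m_j-1|\le\exp\Big(\frac{\rm const}{|\lambda|(1+|y|)}\Big)-1,\qquad
m_j'=i\int_0^\infty e^{2\lambda s}(q_jm_j)(w-is)\,ds .
\]
They satisfy
\begin{equation}\label{meq}
m_j''+2i\lambda m_j'=q_jm_j .
\end{equation}
In case (V) we have $q_j=O(e^y)$, and the kernel is bounded by $se^{s/2}$ for
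$\Re\lambda\le\frac14$. So the iteration converges uniformly on this larger
half-plane.

The functions $\psi_j=e^{i\lambda w}m_j$ solve $\psi_j''=(q_j-\lambda^2)\psi_j$,
and $\psi_1'-v\psi_1$ solves the same equation as $\psi_2$. Let $\lambda=it\ne0$.
On the real axis, these two solutions and their derivatives are $O(e^{-tx})$. Their
Wronskian is constant, hence zero. Comparing them as $y\to-\infty$, we find
$\psi_1'-v\psi_1=i\lambda_-\psi_2$. In the same way
$\psi_2'+v\psi_2=i\lambda_+\psi_1$. These identities extend from the imaginary axis
to $\Pi$ by holomorphy. Thus $e^{i\lambda w}m\in\cS_\lambda$.

It remains to bound $m$ in case (D) for $|\lambda|\le1$ and $|y|\le1/|\lambda|$.
At $y=-1/|\lambda|$ we have a uniform bound. The coefficients of \eqref{gauge} are
$O(|\lambda|)$, and $|e^{\pm\omega/2}|$ is bounded. Gronwall's inequality on
vertical segments of length at most $1/|\lambda|$ therefore gives a uniform bound
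up to $y=0$. \QED

\num\label{nu}
Let $\lambda=it\ne0$ and $\Psi=e^{i\lambda w}m$. Both $\Psi$ and $\iota\Psi$ are
$O(e^{-tx})$ on the real axis, so their determinant vanishes. Hence there is a
number $\nu(\lambda)$ with
\begin{equation}\label{reality}
K(\lambda)\,m(x,\lambda)=\nu(\lambda)\,\overline{m(x,\lambda)},\qquad x\in\R .
\end{equation}
The function $\Re(\bar\nu m_1m_2)$ is bounded and harmonic. It is positive on the
real axis by \eqref{positive}, hence on $\Omega$. Letting $y\to-\infty$, we obtain
\begin{equation}\label{renu}
\Re\nu(it)\ge0,\qquad |\nu(it)|=|it-\kappa| .
\end{equation}

Next we continue $\nu$ to $\Pi$. For imaginary $\lambda\ne0$, a second solution of
\eqref{lax} is $(\lambda_-\psi_1(-\lambda),-\lambda_+\psi_2(-\lambda))^\top$.
Evaluating its determinant with $\Psi$ as $y\to-\infty$ gives
\[
\lambda_+m_1(\lambda)m_2(-\lambda)+\lambda_-m_2(\lambda)m_1(-\lambda)=2\lambda .
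\]
We conjugate this identity, multiply by $\nu$ and insert \eqref{reality}. With
$\hat m_j(\lambda)=\overline{m_j(\bar\lambda)}$, the result at $w=0$ is
\begin{equation}\label{nuformula}
2\lambda\nu=\lambda_+\lambda_-(m_1\hat m_2+m_2\hat m_1)
+\lambda_+Am_1\hat m_1+\lambda_-Bm_2\hat m_2 .
\end{equation}
This formula extends $\nu$ continuously to $\Pi$. The extension is holomorphic in
the interior, real on the negative axis, and $\nu/\lambda\to1$ at infinity.

It is also bounded near $0$. For $\gamma=0$, a factor $\lambda$ cancels in
\eqref{nuformula}. For $\gamma=\frac12$, $\nu$ is meromorphic near $0$, and
\eqref{renu} excludes a pole.

\head{Proposition} {\em There is a number $\lambda_1>0$ such that
\[
\nu(\lambda)=(\lambda-\kappa)\,\frac{\lambda+\lambda_1}{\lambda-\lambda_1}.
\]}

\Proof The function $b=\nu/(\lambda-\kappa)$ is bounded and holomorphic in the left
half-plane. It is continuous and of modulus one at every boundary point other than
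$0$, and $b(\infty)=1$. By the factorization of inner functions
\cite[Chapter~II]{Gar}, such a function is the product of a constant, a factor
$e^{\varepsilon/\lambda}$ with $\varepsilon\ge0$, and a Blaschke product whose
zeros accumulate at most at $0$.

The argument of each factor is nondecreasing as $\lambda=it$ moves upwards. Over
the two half-axes together, each zero contributes $2\pi$, and
$e^{\varepsilon/\lambda}$ contributes an infinite amount if $\varepsilon>0$. On the
other hand, on each half-axis $\arg\nu$ changes by at most $\pi$, by \eqref{renu},
and $\arg(\lambda-\kappa)$ changes by $\pi/2$. So the total increase of $\arg b$ is
at most $3\pi$.

Hence $\varepsilon=0$, and $b$ has at most one zero, counted with multiplicity.
Without a zero we would have $\nu=\lambda-\kappa$, contrary to \eqref{renu}. The
zero is real, because $b$ is real on the negative axis. \QED

\num\label{rational}
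The reality condition \eqref{reality} now continues $m$ across the imaginary axis.

\head{Theorem} {\em There are $n>0$, $|X_0|<1$ and $C\ne0$ such that
\begin{equation}\label{soliton}
e^{\omega}=Ce^{2i\gamma w}\Big(\frac{1+X}{1-\epsilon X}\Big)^2,\qquad
X=X_0e^{-inw},\qquad \epsilon=\frac{n-2\gamma}{n+2\gamma}.
\end{equation}}

\Proof Fix $w=x\in\R$. For $\Re\lambda\ge0$, $\lambda\ne0$, we define
\[
m=\nu K^{-1}m^*=\frac{\lambda+\lambda_1}{(\lambda+\kappa)(\lambda-\lambda_1)}\,
\adj(K)\,m^* .
\]
By \eqref{reality}, this agrees with the earlier definition on the imaginary axis.
By Morera's theorem, $m$ is meromorphic on $\C\setminus\{0\}$, with at most a
simple pole at $\lambda_1$. It is bounded near $0$ and tends to $(1,1)^\top$ at
infinity. Therefore
\[
m_j(w,\lambda)=1+\frac{s_j(w)}{\lambda-\lambda_1}
\]
for real $w$. By holomorphy in $w$, a formula of this kind holds on all of $\Omega$.

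Put $s=s_2$ and $n=2\lambda_1$. Comparing powers of $\lambda$ in \eqref{meq}, we
get $q_2=2is'$ and $s''=2is'(s-\lambda_1)$. As $s$ and $s'$ tend to $0$ for
$y\to-\infty$, it follows that $s'=is(s-n)$. Thus $X=s/(n-s)$ solves $X'=-inX$, and
\[
s=\frac{nX}{1+X},\qquad X=X_0e^{-inw}.
\]
Since $s$ has no pole in $\Omega$, we have $|X_0|<1$.

At $\lambda=-\gamma$, the second row of \eqref{lax} says that $e^{-i\gamma w}m_2$
is a multiple of $e^{-\omega/2}$. (For $\gamma=0$ this holds by continuity in
$\lambda$.) But $m_2(w,-\gamma)=(1-\epsilon X)/(1+X)$, and \eqref{soliton} follows.
\QED

\section{Polynomial Killing fields in the strip}\label{strip}

In this chapter $\omega$ solves (F) or (S), so $\gamma=0$. Let $N$ be the number of
free boundaries, that is, $N=1$ in (F) and $N=2$ in (S).

\num\label{count}
Let $\iota_1$ be the reflection of Proposition~\ref{refl} for the line $y=h$. The
line $y=0$ also defines a reflection $\iota_0:\cS_\lambda\to\cS_{-\bar\lambda}$,
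with $\iota_0\Psi=\overline{K_0(\lambda)\Psi}$ on that line. In (F) we take
$K_0=I$, which is possible because $v$ is real there. In (S) we take
$K_0(\lambda)=K(-\lambda)$. Up to sign, this is the matrix obtained by replacing
$(A,B)$ with $(-A,-B)$, so the proof of Proposition~\ref{refl} applies.

The composition $\iota_0\iota_1$ is a linear endomorphism of $\cS_\lambda$. Let
$T(x,\lambda)$ carry $\Psi(x)$ to $\Psi(x+ih)$. Then $\iota_0\iota_1$ acts on the
values at $x\in\R$ by the matrix
\begin{equation}
\chi(x,\lambda)=K_0^*\,(T^*)^{-1}K\,T,
\end{equation}
where $K$ is taken at $x+ih$ and $K_0$ at $x$. This matrix is entire in $\lambda$,
and
\begin{equation}\label{chiprop}
\chi_x=[U,\chi],\qquad \det\chi=(\lambda^2-\kappa^2)^N,\qquad
\chi(-\lambda)=(-1)^N\sigma_3\chi(\lambda)\sigma_3 .
\end{equation}
Lemma~\ref{transport} gives
\begin{equation}\label{chiasy}
\chi=\lambda^N\Big(e^{-2h\lambda\sigma_1}
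+O\big(|\lambda|^{-1}e^{2h|\Re\lambda|}\big)\Big).
\end{equation}
The two reflections of the $w$-plane compose to a translation of length $2h$. So
$\chi$ corresponds to the monodromy of~\cite{DH}. Whether $\chi(x,\lambda)$ is
scalar does not depend on $x$.

\head{Definition} A \emph{polynomial Killing field} of degree $d$ is a traceless
solution of $\xi_x=[U,\xi]$ on the real axis which is a polynomial in $\lambda$
with leading term $\lambda^d\sigma_1$.

\head{Proposition} {\em Let $t_j=(j+\frac12)\pi/(2h)$. Assume that for all large
integers $j$ the matrix $\chi$ is scalar at no fewer than $2j+1+N-d$ distinct
points of the disk $|\lambda|<t_j$. Then there is a polynomial Killing field of
degree $d$.}

\Proof Let $\chi^\circ$ be the traceless part of $\chi$, and let $e(\lambda)$ be
the upper right entry of $\chi(0,\lambda)$. On the circles $|\lambda|=t_j$ we have
$|\sinh2h\lambda|\ge{\rm const}\cdot e^{2h|\Re\lambda|}$ with a positive constant.
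By \eqref{chiasy} and Rouch\'e's theorem, for large $j$ the function $e$ has as
many zeros in $|\lambda|<t_j$ as $\lambda^N\sinh2h\lambda$, namely $2j+1+N$.

Wherever $\chi$ is scalar, both $\chi^\circ$ and $e$ vanish. Hence the orders of
the poles of $\chi^\circ(0,\lambda)/e(\lambda)$ add up to at most $d$ in each large
disk, and so in $\C$. Let $q$ be a monic polynomial of degree $d$ which clears
these poles, and put
\[
\xi(x,\lambda)=q(\lambda)\,\chi^\circ(x,\lambda)/e(\lambda).
\]
Then $\xi_x=[U,\xi]$. Since $\xi$ is entire in $\lambda$ for $x=0$, it is entire
for every $x$. On the circles $|\lambda|=t_j$, \eqref{chiasy} gives
$\xi=\lambda^d(\sigma_1+O(|\lambda|^{-1}))$. The claim follows from Cauchy's
estimates. \QED

\num\label{weyl}
We will find the scalar points on the imaginary axis, and we start with (F). Put
$\omega_*=\sup_\R|\omega|$ and let $\lambda=it$, $t>0$. On the real axis the system
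\eqref{gauge} is real. With $g_2/g_1=\pm e^{\eta}$ it becomes
\begin{equation}\label{eta}
\eta'=\pm2t\sinh(\eta-\omega),\qquad g_1'=\mp te^{\eta-\omega}g_1 .
\end{equation}
For either sign, the interval $|\eta|\le\omega_*$ is invariant in one direction of
$x$. By compactness, there is a solution which stays in this interval for all
$x\in\R$.

We obtain solutions $\Psi^\pm\in\cS_{it}$ which are real on the real axis,
normalized by $g_1(0)=1$. Each $\Psi^\pm$ decays exponentially as $x\to\pm\infty$
and grows exponentially in the other direction. So they form a basis, and
$\Psi^\pm$ spans the solutions which decay at $\pm\infty$.

The matrices $K$, $T$ and $T^{-1}$ are bounded in $x$. Therefore $\iota_1$
preserves the lines $\C\Psi^\pm$, while $\iota_0\Psi^\pm=\Psi^\pm$. In particular
\[
K(it)\Psi^+=\nu(t)\overline{\Psi^+}\quad\text{for }y=h,\qquad
\iota_0\iota_1\Psi^+=\nu(t)\Psi^+ .
\]
By \eqref{positive} and \eqref{chiprop}, the eigenvalue on $\Psi^-$ is $-\bar\nu$.
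We conclude that
\begin{equation}\label{scalarF}
\chi(it)\text{ is scalar if and only if }\Re\nu(t)=0 .
\end{equation}

\head{Lemma} {\em The solution $\Psi^+$ depends continuously on $t>0$, and its
components have no zeros in $\Omega$. As $t\to\infty$, uniformly on $\Omega$,
\begin{equation}\label{plusasy}
\Psi^+(x+iy)=\psi_1^+(x)\,e^{-ity}\big((1,1)^\top+O(1/t)\big).
\end{equation}}

\Proof A bounded solution on $\R$ of $u'=au+b$ with $a\ge2t$ satisfies
$|u|\le\sup|b|/(2t)$. Apply this to $u=\eta-\omega$, and to the difference of the
bounded solutions $\eta,\tilde\eta$ of \eqref{eta} for two values $t,\tilde t$. We
get
\[
|\eta-\omega|\le\frac{\sup|\omega'|}{2t},\qquad
|\eta-\tilde\eta|\le\frac{|t-\tilde t|}{t}\sinh2\omega_* .
\]
On the real axis, $f=\psi_2^+/\psi_1^+$ equals $e^{\eta-\omega}$. So the first
inequality and Lemma~\ref{transport} give \eqref{plusasy}, and the second gives the
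continuity of $\Psi^+$.

The transport matrices along vertical segments, their inverses and their
$t$-derivatives are bounded uniformly in $x$ and locally uniformly in $t$. Hence
$f:\Omega\to\C\cup\{\infty\}$ depends continuously on $t$ in the spherical metric,
uniformly on $\Omega$.

Let $J$ be the set of those $t>0$ for which $f$ and $1/f$ are bounded on $\Omega$.
It is open, and it contains all large $t$. For $t\in J$, the maximum principle for
bounded holomorphic functions on a strip bounds $|f|^{\pm1}$ by its boundary
values. These are at most $e^{2\omega_*}$ for $y=0$, and by \eqref{delta} they are
bounded locally uniformly in $t$ for $y=h$. So $J$ is also closed in $(0,\infty)$,
and $J=(0,\infty)$. Since $\Psi^+$ vanishes nowhere, neither of its components has
a zero. \QED

\num\label{bed}
We can now follow the argument of $\nu$ from $t=0$ to $t=\infty$.

\head{Theorem} {\em Every solution of {\rm(F)} has a polynomial Killing field of
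degree $2$.}

\Proof By Lemma~\ref{weyl}, $\psi_1^+\psi_2^+=g_1g_2$ has a continuous argument on
$\Omega$ which vanishes at $w=0$. Let $\varphi(t)$ be its value at $w=ih$, and let
$\delta(t)$ be the angle of Lemma~\ref{pos} at this point. Then
$\Theta=\varphi+\delta$ is a continuous branch of $\arg\nu(t)$.

As $t\to0$, the functions $g_1,g_2$ vary by $O(t)$ on the segment $[0,ih]$, while
$g_1(0)=1$ and $e^{-\omega_*}\le g_2(0)\le e^{\omega_*}$. Hence $\varphi\to0$. Also
$\delta\to0$, by \eqref{delta}. As $t\to\infty$, \eqref{plusasy} gives
$\varphi=-2ht+o(1)$, and \eqref{delta} gives $\delta\to\pi/2$. Thus
\[
\Theta(0+)=0,\qquad \Theta(t_j)=-j\pi+o(1).
\]
For large $j$, the function $\Theta$ therefore takes the $j$ values
$-\frac\pi2,-\frac{3\pi}2,\dots,-(j-\frac12)\pi$ on $(0,t_j)$. By \eqref{scalarF}
and the symmetry in \eqref{chiprop}, $\chi$ is scalar at $2j$ distinct points of
$|\lambda|<t_j$. So Proposition~\ref{count} applies with $N=1$ and $d=2$. \QED

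\num\label{sheet}
For a sheet, Floquet solutions take the place of $\Psi^\pm$.

\head{Theorem} {\em Every solution of {\rm(S)} has a polynomial Killing field of
degree $4$.}

\Proof Translation by $L$ acts on $\cS_{it}$ with determinant one. It commutes with
the antilinear bijections $\iota_0,\iota_1$, so its trace is real. The trace is $2$
for $t=0$, by \eqref{gauge}. It is $e^{tL}(1+O(1/t))$ for $t\to\infty$, by
Lemma~\ref{transport}.

Let $t_*\ge0$ be the largest $t$ at which the trace equals $2$. For $t>t_*$ the
eigenvalues are $e^{\mp pL}$, where $p=p(t)>0$ is continuous, $p(t_*+)=0$ and
$p=t+O(1/t)$ at infinity. Both reflections preserve the two eigenlines.

Let $\Psi$ be an eigenvector for $e^{-pL}$. Then there are numbers $\nu_0,\nu_1$
with
\[
K(it)\Psi=\nu_1\overline\Psi\quad\text{for }y=h,\qquad
K(-it)\Psi=\nu_0\overline\Psi\quad\text{for }y=0,
\]
and $\iota_0\iota_1\Psi=\nu_1\bar\nu_0\Psi$. By \eqref{positive} and
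\eqref{chiprop}, the eigenvalue on the other line is $\bar\nu_1\nu_0$. So
$\chi(it)$ is scalar if $\nu_1\bar\nu_0$ is real.

The function $e^{2pw}\psi_1\psi_2$ has period $L$. By \eqref{positive}, its values
on each boundary line lie in an open half-plane bounded by a line through $0$. By
the argument principle it has no zeros in $\Omega$, and it has a periodic
logarithm. By Cauchy's theorem this logarithm has the same mean on both lines.

Let $\delta_1,\delta_0$ be the angles of Lemma~\ref{pos} on the upper and the lower
line. Averaging the relations $\arg\nu_j=\delta_j+\arg(\psi_1\psi_2)$, we see that
\[
\Theta(t)=\langle\delta_1\rangle-\langle\delta_0\rangle-2hp
\]
is a continuous branch of $\arg(\nu_1\bar\nu_0)$ on $(t_*,\infty)$. By
\eqref{delta},
\[
\liminf_{t\to t_*}\Theta\ge-2\arctan(t_*/\kappa)>-\pi .
\]
As $t\to\infty$, Lemma~\ref{transport} with $u=-L$ shows that $\psi_2/\psi_1\to1$
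uniformly. Hence $\delta_1\to\pi/2$, $\delta_0\to-\pi/2$ and
$\Theta(t_j)=-(j-\frac12)\pi+o(1)$. So $\Theta$ takes the values
$-\pi,\dots,-(j-1)\pi$ on $(t_*,t_j)$. By symmetry, this gives $2j-2$ nonzero
scalar points in $|\lambda|<t_j$.

At $\lambda=0$ the functions $g_1,g_2$ are constant, and both reflections act by
$(g_1,g_2)\mapsto(\beta\bar g_2,\alpha\bar g_1)$. Thus $\chi(0)=\alpha\beta I$ is
scalar as well. Proposition~\ref{count} applies with $N=2$ and $d=4$. \QED

\section{Explicit description of steady capillary flows}\label{explicit}

We now prove the four parts of Theorem~\ref{main}.

\num\label{crapper}
Let us determine when \eqref{soliton}, with $\epsilon>0$ and $0<r=|X_0|^2<1$,
satisfies \eqref{bc}. On the real axis put $P=|1+X|^2$ and $Q=|1-\epsilon X|^2$.
Then
\[
e^\tau=|C|\frac PQ,\qquad
\theta_x=2\gamma+\frac{n(1-r)}P-\frac{n(1-\epsilon^2r)}Q,
\]
and $\epsilon P+Q$ is equal to the constant $M=(1+\epsilon)(1+\epsilon r)$. It
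follows that
\[
A-B=\frac{\alpha}{|C|}\Big(\frac MP-\epsilon\Big)
-\frac{\beta|C|}{\epsilon}\Big(\frac MQ-1\Big).
\]
The functions $1$, $1/P$, $1/Q$ are linearly independent. So \eqref{bc} requires
\begin{equation}\label{ab}
\frac{\alpha}{|C|}=\frac{n(1-r)}{(1+\epsilon)(1+\epsilon r)},\qquad
\beta|C|=\frac{n\epsilon(1-\epsilon^2r)}{(1+\epsilon)(1+\epsilon r)} .
\end{equation}
These conditions are also sufficient, since they make the constant term of $A-B$
equal to $n(1-\epsilon)/(1+\epsilon)=2\gamma$.

In case (D) we have $\epsilon=1$. Theorem~\ref{rational} and \eqref{ab} then give
part~1.

In case (V), a non-circular solution has $\beta>0$ by Lemma~\ref{reg}. So
Theorem~\ref{rational} applies, and $X_0\ne0$. After changing the argument of $C$,
\begin{equation}\label{Zprime}
Z'(\zeta)=C\Big(\frac{1+X}{1-\epsilon X}\Big)^2
=C\big(1+2(1+\epsilon)X_0\zeta^{-n}+\dots\big).
\end{equation}
As $Z'$ is single-valued, $n$ is an integer. As $Z$ is single-valued, $n\ne1$.
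Differentiation shows that the map in part~3 is a primitive of \eqref{Zprime}.
Together with \eqref{ab}, this proves part~3.

\num\label{weber}
The Weber number of a bubble of area $\pi R^2$ is ${\rm We}=2\alpha/R$. In physical
terms it is $\varrho\Gamma^2/(4\pi^2RT_0)$, where $\varrho$ is the density,
$\Gamma$ the circulation and $T_0$ the surface tension.

\head{Corollary} {\em Every solution of {\rm(V)} with ${\rm We}\le3$ is a circle.
The number $3$ cannot be increased.}

\Proof Take a non-circular solution and scale it so that $|C|=1$. By \eqref{ab},
the area theorem and Parseval's identity,
\[
\alpha=\frac{n+1}2\,\frac{1-r}{1+\epsilon r},\qquad
R^2\le1-\frac{4(1+\epsilon)^2}{n-1}\,r,\qquad \ell\ge1+(1+\epsilon)^2r .
\]
If $n\le4$, then $2(1+\epsilon)>n-1$. Hence
$R^2<1-2(1+\epsilon)r\le\big(\frac{1-r}{1+\epsilon r}\big)^2$, and
${\rm We}>n+1\ge3$.

Let $n\ge5$, so that $\epsilon\ge\frac23$, and suppose ${\rm We}\le3$. By
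\eqref{poho}, $\ell<\alpha\le\frac32$. This forces $r<\frac15$, and then
$\alpha\ge2$, a contradiction.

For $n=2$ and $r\to0$, the maps $Z$ are injective and ${\rm We}\to3$. \QED

\num\label{killing}
For the strip, we write a polynomial Killing field of degree $d$ as
\[
\xi=\sum_{j=0}^d\lambda^j\mat{a_j}{b_j}{c_j}{-a_j}.
\]
With coefficients of negative index set to zero, $\xi_x=[U,\xi]$ gives
\[
a_j'=i(c_{j-1}-b_{j-1}),\qquad b_j'=2vb_j-2ia_{j-1},\qquad
c_j'=-2vc_j+2ia_{j-1}.
\]
Thus $b_0$ is a constant multiple of $e^{\omega}$, and $c_0$ is a constant multiple
of $e^{-\omega}$. From $b_d=c_d=1$ we get
\begin{equation}\label{top}
a_{d-1}=-iv,\qquad b_{d-2}-c_{d-2}=v' .
\end{equation}

Let $d=4$. Then $(b_2+c_2)'=2vv'$, so $b_2+c_2=v^2+\frac12C_0$. Furthermore
\[
v''=(b_2-c_2)'=2v^3+C_0v-4ia_1 .
\]
One more differentiation gives $v'''=6v^2v'+C_0v'+4(c_0-b_0)$. This is
\eqref{ode4} on the real axis, and hence on $\Omega$. By Theorem~\ref{sheet},
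part~4 is proved.

\num\label{kinn}
In case (F), Theorem~\ref{bed} and \eqref{top} with $d=2$ give
\[
\omega''=C_1e^{\omega}+C_2e^{-\omega}.
\]
Assume that $\omega$ is not constant. It is real and bounded on $\R$, so $C_1$ and
$C_2$ are real. They have strictly opposite signs, since otherwise $\omega$ would
be convex or concave. Thus $\omega''=C_3\sinh(\omega-\omega_0)$ with real
constants. If $C_3>0$, then $(\omega-\omega_0)^2$ would be convex. So $C_3<0$, and
$\omega$ is periodic.

The function $G=e^{\omega/2}$ oscillates between two values $0<G_-<G_+$. By the
energy integral, $G'^2$ is a positive multiple of $(G_+^2-G^2)(G^2-G_-^2)$.
Therefore
\[
G=G_+\dn(\mu(w-x_0),k),\qquad k'=G_-/G_+,\quad\mu>0 .
\]
This function has no zeros or poles in $\Omega$ if and only if
$\mu h<\mathbf K(k')$.

It remains to evaluate \eqref{bc}. The function $D(u)=\dn(u,k)$ solves
$D'^2=(1-D^2)(D^2-k'^2)$. So $D(u)=k'\sn(iu+u_0,k')$ for a suitable constant $u_0$.
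The addition theorem for $\sn$ gives
\[
D'(u)D(\bar u)-D(u)D'(\bar u)=i\sn(2\Im u,k')\,\big(k'^2-|D(u)|^4\big).
\]
For $u=\mu(x-x_0+ih)$ this says
\[
\theta_x=\mu\sn(2\mu h,k')\big(k'^2|D|^{-2}-|D|^2\big).
\]
Here $e^\tau=C|D|^2$ with $C=G_+^2$. The function $\tau$ is not constant on $y=h$,
since otherwise it would be constant on $\Omega$, by reflection in the bed and the
maximum principle. So \eqref{bc} holds exactly for the values of $\alpha$ and
$\beta$ in part~2. This completes the proof of Theorem~\ref{main}. \QED

\num
We close by comparing the result with related work. In case (D), $\tau$ is a bounded
harmonic function whose normal derivative is a hyperbolic sine of $\tau$.
Toland~\cite{To} classified the bounded solutions for the ordinary sine, that is,
for the Peierls--Nabarro equation, by relating them to the Benjamin--Ono equation.
Kilian and Smith~\cite{KS} showed that periodic solutions of the elliptic
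sinh-Gordon equation on a strip with integrable boundary conditions are of finite
type. A proof of uniqueness needs a sharp bound on the type, and this is what
Lemma~\ref{pos} provides.

As in~\cite{DH}, the type can be expressed by a hyperelliptic curve. Replace
$\xi(\lambda)$ by $\frac12(\xi(\lambda)-\sigma_3\xi(-\lambda)\sigma_3)$. Then
$\det\xi$ is a polynomial of degree $d$ in $E=\lambda^2$ which does not depend on
$x$. The curve $Y^2=E\det\xi$ has genus at most one over a flat bed and at most two
for a periodic sheet. In particular, any exact solutions underlying the branches
computed in~\cite{BV} have genus at most two.

Part~4 of Theorem~\ref{main} is only a necessary condition. We have not determined
which solutions of \eqref{ode4} are sheets. Moreover, its proof uses periodicity,
which was not needed in (D) and (F). This suggests the

\head{Conjecture} Equation \eqref{ode4} remains valid if the periodicity in (S) is
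replaced by the boundedness of $\tau$.

\end{document}
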